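# The classification of four-dimensional topological field theories over ℂ, and exotic smooth structures in positive characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every oriented four-dimensional TQFT with values in complex vector spaces is isomorphic to a finite direct sum of twisted finite gauge theories. No semisimplicity, unitarity or extension to higher codimension is assumed. In particular, no such theory detects exotic smooth structures on closed manifolds. In contrast, over every field of positive characteristic we construct a TQFT that distinguishes two homeomorphic simply connected closed 4-manifolds. With super vector spaces the construction works over every field.

## 1. Introduction

Manifolds are smooth, compact and oriented. Embeddings, diffeomorphisms and homeomorphisms preserve orientation. A *TQFT over $k$* is a symmetric monoidal functor $\mathrm{Bord}_d\to\mathrm{Vect}_k$ [At], with $d=4$ unless stated otherwise. A *super TQFT* takes values in super vector spaces. An *exotic pair* is a pair of closed connected 4-manifolds that are homeomorphic but not diffeomorphic.

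Turaev [Tu] classified two-dimensional homotopy field theories. He proved that in characteristic zero the semisimple ones are direct sums of rescaled cohomological theories, and presented this as a step towards dimensions three and four. In dimension four, two basic questions have remained open even when the target space is a point. What are all the theories? Can one of them distinguish an exotic pair? Reutter [Re] calls the second "a major open problem in quantum topology".

### Previous results

The best previous results all need additional hypotheses.

* Unitary TQFTs do not distinguish s-cobordant 4-manifolds [FK+].
* If the algebras $Z(S^3)$ and $Z(S^1\times S^2)$ are semisimple, then $Z$ is a stable diffeomorphism invariant and so distinguishes no exotic pair [Re]. This covers unitary and once-extended theories, and every example known so far [Re, No].
* Reutter and Schommer-Pries [RS] construct finite gauge theories in great generality. These detect stable diffeomorphism of 4-manifolds with finite fundamental group. Unoriented theories can distinguish some non-orientable exotic pairs that are not stably diffeomorphic [RS, Hö].
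* Topological orders in 3+1 dimensions are classified by finite gauge theories [LKW, LW, JF]. That setting assumes finite semisimple higher categories of extended operators from the outset.

### New results

For a connected manifold $M$ of dimension at least 3, let $\Pi(M)$ be the fundamental group of its oriented frame bundle. The essential loop in a fibre gives a central element $\zeta$ with $\zeta^2=1$ and $\Pi(M)/\langle\zeta\rangle=\pi_1M$.

A *marked group* is a group with a distinguished central element of square 1. Morphisms, denoted $\mathrm{Hom}_*$, preserve this element. Let $(G,z)$ be a finite marked group. A *$(G,z)$-structure* is a tangential structure with group $(\mathrm{Spin}\times G)/\langle(-1,z)\rangle$. On connected $M$, such structures are classified by $\mathrm{Hom}_*(\Pi(M),G)$ modulo conjugation. For $z=1$ they are principal $G$-bundles. Let $\Omega_4^{G,z}$ be their bordism group.

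**Theorem A.** *For each finite marked group $(G,z)$, character $\alpha:\Omega_4^{G,z}\to\mathbb C^\times$ and $\lambda\in\mathbb C^\times$, there is a TQFT over $\mathbb C$, unique up to isomorphism, whose value on closed connected manifolds is*
$$Z(X)=\frac{\lambda^{\chi(X)}}{|G|}\sum_{\rho\in\mathrm{Hom}_*(\Pi(X),G)}\alpha(X,\rho).\tag{1}$$
*Every four-dimensional TQFT over $\mathbb C$ is isomorphic to a finite direct sum of these.*

Existence is essentially in [RS]. The main new assertion is that there are no other theories.

**Theorem B.** *A TQFT over a field $k$ that distinguishes an exotic pair exists if and only if $\operatorname{char}k>0$. A super TQFT that distinguishes an exotic pair exists over every field. In both cases the pair can be taken simply connected.*

The examples come from a realization theorem. Let $f$ be a $k$-valued diffeomorphism invariant of closed connected $d$-manifolds. For a closed connected $(d-1)$-manifold $Y$, form the matrix $f_Y(M,N)=f(M\cup_YN)$, indexed by connected bordisms $M:\emptyset\to Y$ and $N:Y\to\emptyset$.

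**Theorem C.** *Let $d\ge2$, and suppose $f(X)=0$ whenever $b_1(X)>0$. Then $f$ is the partition function of a super TQFT if and only if every $f_Y$ has finite rank. If $\operatorname{char}k>0$, the same holds with an ordinary TQFT.*

We apply Theorem C to an invariant derived from Seiberg–Witten theory. The examples therefore do not give a gauge-theory-free proof that exotic pairs exist.

### Method

The decisive fact in characteristic zero is that $Z(S^1\times Y)=\dim Z(Y)$ is a non-negative integer. This bounds the eigenvalues of certain operators attached to lens spaces. Adams operations show that nilpotents in $Z(S^3)$ would make those eigenvalues unbounded (§3). We then recover $G$ from operators supported on graphs (§4) and finish with a Tannakian argument (§5). Theorem C exploits the opposite situation, in which all categorical dimensions vanish (§6).

Several ideas are borrowed. The role of nilpotence of $S^2\times S^2$ was observed by Quinn; see [Re]. The recovery of $G$ resembles V. Lafforgue's treatment of pseudocharacters. The passage from positivity to uniqueness is in the spirit of Doplicher–Roberts reconstruction, which McNamara has advocated for unitary field theories. Section 6 starts from the universal construction of [BHMV], and finite-rank conditions of this kind appear in [FLS].

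## 2. Graph operators

In §§2–5 the field is $\mathbb C$. Write $M^\circ$ for $M$ minus an open ball, and put $S=S^1\times S^2$.

### 2.1. Standard facts

**(F1)** Gluing the two ends of a bordism $W:Y\to Y$ gives a closed manifold with invariant $\operatorname{tr}Z(W)$.

**(F2)** In dimension $d\geq 2$, the space $Z(S^{d-1})$ is a commutative Frobenius algebra, with counit $\varepsilon$. Punctured closed manifolds multiply by connected sum. The *handle element* $h=Z((S^1\times S^{d-1})^\circ)$ satisfies $\varepsilon(hb)=\operatorname{tr}(b)$, where $\operatorname{tr}(b)$ is the trace of multiplication by $b$. The decomposition of this algebra into local blocks induces a direct sum decomposition of $Z$ [Sa].

**(F3)** Each block $eB$ of a commutative Frobenius algebra $B$ has a one-dimensional socle. It is spanned by $eh$, and $\varepsilon(eh)=\dim eB$. The spectral radius of $b\in B$ is $r(b)=\limsup_m|\operatorname{tr}(b^m)|^{1/m}$.

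**(F4)** Suppose $\gamma$ is central in a group $\Gamma$ and has finite order in $\Gamma^{\rm ab}$. Then in any finite-dimensional representation its eigenvalues are roots of unity. To see this, take the determinant of $\Gamma$ on each generalized eigenspace of $\gamma$.

We use (F4) in two cases. An elementary matrix of $SL_3(\mathbb Z)$ is a central commutator in a Heisenberg subgroup. A nonseparating Dehn twist in genus at least 3 is central in the mapping class group of the cut surface, which has finite abelianization [Ko]; compare [AS].

### 2.2. Insertions

Let $F_n$ be the free group on $t_1,\dots,t_n$, and let $\hat F_n=F_n\times\langle\zeta\rangle$ be the free marked group. We identify homomorphisms from $F_n$ to a marked group with morphisms from $\hat F_n$. We also identify $F_m*F_n=F_{m+n}$, and write $t=t_1$.

Let $K_n\subset\mathbb R^3$ be the standard handlebody of genus $n$, and put $U_n=I\times K_n\subset\mathbb R^4$. The constant framing identifies $\Pi(U_n)$ with $\hat F_n$. We regard $U_1$ as the tubular neighbourhood $S^1\times D^3$ of a round circle.

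**Lemma 2.1.** *Let $M$ be a connected 4-manifold. Isotopy classes of embeddings $\bigsqcup_iU_{n_i}\to\operatorname{int}M$ correspond bijectively to tuples of conjugacy classes of homomorphisms $F_{n_i}\to\Pi(M)$.*

*Proof.* The source is a parallelized thickening of a graph. By immersion theory, regular homotopy classes of immersions correspond to homotopy classes of maps from the graph to the frame bundle. Generic maps of a graph to a 4-manifold are embeddings, and so are all members of a generic one-parameter family. Now shrink the thickening towards the graph. ∎

Put $B_n=Z(\partial U_n)$. Given $u_i:F_{n_i}\to\Pi(M)$ and $b_i\in B_{n_i}$, remove the corresponding handlebodies and feed the $b_i$ into the new boundary components. By Lemma 2.1 this defines a vector
$$Z(M;(u_1,b_1),\dots,(u_s,b_s))\in Z(\partial M).$$
Define
$$bb'=Z(U_n;(\mathrm{id},b),(\mathrm{id},b')),\qquad 1=Z(U_n),\qquad v_*b=Z(U_n;(v,b))$$
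for $v:F_m\to\hat F_n$. Composition of embeddings gives the following rules.

**(R)** An insertion $(u,1)$ may be erased. The two insertions $(u,b),(u,b')$ may be replaced by $(u,bb')$. The insertion $(u,v_*b)$ may be replaced by $(uv,b)$.

Thus $B_n$ is a commutative associative unital algebra. The map $v_*$ is an algebra homomorphism, functorial in $v$ and unchanged when $v$ is conjugated.

The double of $U_n$ is $X_n=\partial(D^2\times K_n)=\#^n(S^1\times S^3)$, and $\Pi(X_n)=\hat F_n$. Put $\varepsilon_n(b)=Z(X_n;(\mathrm{id},b))$. Rotation of $D^2$ carries one half of $X_n$ to the other. We may therefore compute $\varepsilon_n(bb')$ with one insertion in each half, where the complement is a cylinder. So this pairing is nondegenerate, and $B_n$ is a Frobenius algebra.

Put $A=B_0$, $B=B_1$ and $\varepsilon=\varepsilon_1$. Let $\iota:A\to B$ and $d:B\to A$ be induced by $F_0\to F_1\to F_0$. Then $d\iota=\mathrm{id}$.

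Let $\Omega=Z(D^2\times S^2)\in B$. Inserting $\Omega$ along $t\mapsto g\in\Pi(M)$ performs surgery. The result $M_g$ has $\Pi(M_g)=\Pi(M)/\langle\!\langle g\rangle\!\rangle$. For $g=1$ it is $M\#(S^2\times S^2)$. Since $t$ becomes trivial after surgery along $t$, we obtain
$$\Omega b=\Omega\,\iota(db),\qquad d\Omega=\sigma:=Z((S^2\times S^2)^\circ).\tag{2}$$

Finally, the essential loop in $SO(4)$ defines a diffeomorphism of $S^1\times S^3$ inducing $t\mapsto t\zeta$. We call it the *twist*. For odd $n$ it exchanges $t^n$ and $t^n\zeta$.

## 3. Automatic semisimplicity

By (F2), we may assume that $Z$ is nonzero and indecomposable. Then $A$ is local. Let $\kappa:A\to\mathbb C$ be its character.

### 3.1. Lens spaces give bounded operators

Let $L_n$ be the lens space $L(n,1)$, with the orientation arising in the following proof.

**Lemma 3.1.** *Let $T$ be a three-dimensional TQFT with $T(S^2)=\mathbb C$. Then the scalars $T(L_n^\circ)$ are bounded in $n$.*

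*Proof.* Let $R=T(S^1\times S^1)$ be the Frobenius algebra of the two-dimensional theory $T(S^1\times-)$. Let $\gamma$ be a nonseparating Dehn twist of the one-holed torus. Let $a_n\in R$ be the vector of the mapping torus of $\gamma^n$. Then $a_0$ is the handle element of $R$.

By (F1), $\operatorname{tr}(a_n^m)=\varepsilon_R(a_0a_n^m)$ is the trace of $(\gamma_1\cdots\gamma_m)^n$ on $T(\Sigma_{m+1})$. Here the $\gamma_i$ are twists about disjoint nonseparating curves in the closed surface of genus $m+1$. For $m\ge2$, (F4) gives
$$|\operatorname{tr}(a_n^m)|\le\dim T(\Sigma_{m+1})=\operatorname{tr}(a_0^m).$$
Hence $r(a_n)\le r(a_0)$.

Insertion along a zero-framed unknot in $D^3$ is a unital algebra homomorphism $\delta:R\to\mathbb C$, because two parallel copies form an unlink. It sends $a_n$ to the punctured open book with monodromy $\gamma^n$. This open book is $L_n\#S$. Therefore
$$|T(L_n^\circ)\,T(S^\circ)|=|\delta(a_n)|\le r(a_0).$$
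The scalar $T(S^\circ)$ is the handle element of $T(S^2)$, so it is nonzero. ∎

The algebra $B$ is the sphere algebra of the three-dimensional theory $Z(S^1\times-)$. For a closed connected 3-manifold $Y$, put $c(Y)=Z(S^1\times Y^\circ)\in B$. The handle element of $B$ is $h=c(S)$, and
$$\varepsilon(c(Y_1)\cdots c(Y_m))=\dim Z(Y_1\#\cdots\#Y_m).\tag{3}$$

Let $e_j$ be the primitive idempotents of $B$, and put $J=\{j:\dim e_jB=1\}$. For $j\in J$ write $e_jb=b_je_j$, so that $h_j\ne0$. For $j\notin J$ the element $e_jh$ is nilpotent. Hence
$$\operatorname{tr}(hb)=\sum_{j\in J}h_jb_j.\tag{4}$$

**Lemma 3.2.** *The spectral radius of $c(L_n)$ is bounded in $n$.*

*Proof.* A 1-handle followed by a cancelling 2-handle shows that $\dim Z(Y)\le\dim Z(Y\#S)$. Put $c=c(L_n)$. By (3) and (4),
$$0\le\operatorname{tr}(c^m)=\dim Z(S\#mL_n)\le\dim Z(S\#S\#mL_n)=\sum_{j\in J}h_jc_j^m.$$
So $r(c)\le\max_{j\in J}|c_j|$. Apply Lemma 3.1 to the summands of $Z(S^1\times-)$ indexed by $J$. ∎

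### 3.2. Adams operations

Let $\psi^n:B\to B$ be induced by $t\mapsto t^n$. These are algebra homomorphisms, with $\psi^m\psi^n=\psi^{mn}$ and $\psi^n\iota=\iota$.

**Lemma 3.3.** *There are an even integer $N>0$ and an algebra grading $B=\bigoplus_{k\ge0}B^{(k)}$ such that $\psi^n$ acts on $B^{(k)}$ by $n^k$ for all positive $n\equiv1\pmod N$.*

*Proof.* An unknotted solid torus in $D^3$ gives $T^2\times D^2\subset S^1\times D^3=U_1$. Let $x$ be the coordinate on the first circle and $y$ the coordinate along the unknot. The translation-invariant framing gives $\Pi(T^2\times D^2)=\langle x\rangle\times\langle y\rangle\times\langle\zeta\rangle$. In $\Pi(U_1)$ the class $x$ becomes $t\zeta^a$ for some $a$, and one class $y'\in\{y,y\zeta\}$ becomes $\zeta^a$.

The diffeomorphism $E(x,y,w)=(x+y,y,w)$ satisfies $E^n(y')=x^ny'$. For odd $n$, this becomes $t^n$ in $\Pi(U_1)$. Consequently
$$\psi^n=P\circ Z(E|_{T^3})^n\circ Q\qquad(n\text{ odd}),$$
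where $Q(b)=Z(T^2\times D^2;(y',b))$ and $P$ is the map of the complement of $T^2\times D^2$ in $U_1$.

By (F4), $Z(E|_{T^3})^N$ is unipotent for some even $N$. So for $n\equiv1\pmod N$ we have a polynomial expression $\psi^n=\sum_kn^kp_k$. Comparing coefficients in $\psi^m\psi^n=\psi^{mn}$ shows that the $p_k$ are orthogonal idempotents. Their sum is $\psi^1=\mathrm{id}$. Their images form an algebra grading because $\psi^{N+1}$ is multiplicative. ∎

Idempotents of a non-negatively graded commutative algebra have degree zero. So each block $e_jB$ is graded, and its socle is homogeneous of some degree $k_j\ge0$. Clearly $k_j=0$ for $j\in J$.

**Lemma 3.4.** *If $k_j=0$, then $j\in J$.*

*Proof.* Let $q\equiv1\pmod N$ be prime. Take a rotation of $S^3$ of order $q$ and a ball whose $q$ translates are disjoint. Replace these balls equivariantly by copies of $S^\circ$. This gives a diffeomorphism $\varphi$ of $\#^qS$ of order $q$.

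Its mapping torus is obtained from $S^1\times S^3$ by replacing a neighbourhood of a loop of degree $q$ with $S^1\times S^\circ$. After applying the twist if necessary, the class of this loop is $t^q$. By (F1) and (F3),
$$\operatorname{tr}Z(\varphi)=\varepsilon(\psi^qh)=\sum_jq^{k_j}\dim e_jB.$$
If an operator of order dividing $q$ has integer trace, that trace is congruent to the dimension modulo $q$. Hence (3) and (4) give
$$\sum_{k_j=0}\dim e_jB\equiv\varepsilon(h^q)=\sum_{j\in J}h_j^{\,q-1}\pmod q.\tag{5}$$

All power sums of the $h_j$ are integers, again by (3) and (4). So the $h_j$ are algebraic. There are infinitely many primes $q$ that split completely in $\mathbb Q(e^{2\pi i/N},h_j:j\in J)$ and above which all $h_j$ are units. These primes satisfy $q\equiv1\pmod N$, and $h_j^{q-1}\equiv1$ modulo any prime above $q$. Thus (5) forces $\sum_{k_j=0}\dim e_jB=|J|$. The blocks in $J$ already account for this sum. ∎

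### 3.3. Conclusion

**Proposition 3.5.** *$A=\mathbb C$ and $\sigma\neq0$.*

*Proof.* Define $\tau:B\to A$ by $\tau(b)=Z(X_1^\circ;(\mathrm{id},b))$. Then $\tau(\iota(a)b)=a\tau(b)$. Also $\tau(\Omega)=1$, since surgery on $S^1\times S^3$ along $t$ gives $S^4$.

Let $s$ span the socle of $A$, and put $\omega=\iota(s)\Omega$. By (2), $\omega b=\kappa(db)\omega$ for all $b$. Moreover $\tau(\omega)=s\ne0$. So $\omega$ spans the socle of the block $e_0B$ belonging to the character $\kappa d$. For positive $n\equiv1\pmod N$,
$$n^{k_0}s=\tau(\psi^n\omega)=s\,\tau(\psi^n\Omega)=\kappa(\tau\psi^n\Omega)\,s.\tag{6}$$

The complement of $U_1$ in $S^4$ is $D^2\times S^2$. Therefore $d(c(Y))$ is the vector of the punctured spun manifold $\partial(D^2\times Y^\circ)$.

Now $L_n^\circ$ is a solid torus with one 2-handle attached along a curve of degree $n$. So $\partial(D^2\times L_n^\circ)$ is obtained from $S^1\times S^3$ by surgery on a loop of degree $n$. For odd $n$ the twist exchanges the two framings, so $d(c(L_n))=\tau\psi^n\Omega$.

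By (6), $n^{k_0}$ is thus an eigenvalue of $c(L_n)$. Lemma 3.2 gives $k_0=0$, and Lemma 3.4 gives $\dim e_0B=1$.

The surjection $d:B\to A$ factors through $e_0B$, so $A=\mathbb C$. We may then take $s=1$. Thus $\Omega$ is a nonzero multiple of $e_0$, and $\sigma=d\Omega\ne0$. ∎

Replacing $Z(W)$ by $\lambda^{\chi(W)}Z(W)$ multiplies $\sigma$ by $\lambda^2$. **From now on we normalize so that $\sigma=1$.**

**Proposition 3.6.** *Every $B_n$ is semisimple.*

*Proof.* Let $b\in B_n$ be nilpotent, and put $Y=\#^nS$. Then $Y^\circ$ is $K_n$ with $n$ 2-handles attached along null-homotopic curves. Insert $b$ along $I\times K_n\subset S^1\times Y^\circ$ to obtain $c\in B$.

For $m\ge1$, the number $\operatorname{tr}(c^m)=\varepsilon(hc^m)$ is the trace of an operator $D$ on $Z(S\#mY)$, namely the cylinder with $m$ insertions of $b$. By (R), $D^l$ is the cylinder with insertions of $b^l$. So $D$ is nilpotent and $\operatorname{tr}(c^m)=0$. Hence $c$ is nilpotent and $dc=0$.

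The manifold $\partial(D^2\times Y^\circ)$ is spin, and is obtained from $X_n=\partial(D^2\times K_n)$ by $n$ surgeries on null-homotopic circles. It is therefore $X_n\#n(S^2\times S^2)$, with $b$ inserted along $U_n\subset X_n$. Thus
$$0=\varepsilon_0(dc)=\sigma^n\varepsilon_n(b).$$
So $\varepsilon_n$ vanishes on the nilradical of $B_n$. The nilradical is an ideal and the Frobenius pairing is nondegenerate, so the nilradical is zero. ∎

## 4. The gauge group and the action

Let $P_n$ be the finite set of characters of $B_n$, so that $B_n$ is the algebra of functions on $P_n$. Write $e_y$ for the idempotent of $y\in P_n$. Nondegeneracy gives $\varepsilon_n(e_y)\neq0$. Each $v:F_m\to\hat F_n$ induces $v^*:P_n\to P_m$. By (3), $|P_n|=\varepsilon(h^n)$ grows at most exponentially in $n$.

Let $X$ be closed and connected, with a base frame. For $u:F_n\to\Pi(X)$ and $b\in B_{r+n}$, put
$$\langle X;u,b\rangle=Z(U_r\#X;(\mathrm{id}*u,b))\in B_r.$$
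Connected sums are formed next to the base frames, and inclusions of free factors are suppressed from the notation. We have
$$\langle X;u,b\rangle\langle X';u',b'\rangle=\langle X\#X';u*u',bb'\rangle,\tag{7}$$
$$\varepsilon_r\langle X_n;\mathrm{id},b\rangle=\varepsilon_{r+n}(b).\tag{8}$$

Indeed, the left side of (7) is obtained by taking two parallel copies of $U_r$ in $U_r$ and replacing them with $U_r\#X$ and $U_r\#X'$. The result is $U_r\#X\#X'$ with both insertions, and (R) merges them. Equation (8) is the identity $X_r\#X_n=X_{r+n}$. Taking $X'=S^4$ in (7) shows that the bracket is $B_r$-linear.

**Lemma 4.1.** *If $y\in P_{r+m}$ and $y'\in P_{r+n}$ restrict to the same $x\in P_r$, then some point of $P_{r+m+n}$ restricts to both.*

*Proof.* By $B_r$-linearity, $\langle X_m;\mathrm{id},e_y\rangle$ is a multiple of $e_x$. It is nonzero by (8). The same holds for $y'$. By (7), $e_ye_{y'}\ne0$ in $B_{r+m+n}$. ∎

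If $x\in P_r$ has $s$ extensions to $P_{r+1}$, then Lemma 4.1 gives $|P_{r+n}|\ge s^n$. So $s$ is bounded independently of $r$ and $x$. **Fix $r$ and $x$ for which $s$ is maximal.** Let $G_n\subset P_{r+n}$ be the set of extensions of $x$, and put $G=G_1$.

**Lemma 4.2.** *$G$ is a finite marked group, and $G_n=\mathrm{Hom}_*(\hat F_n,G)$ naturally in $\hat F_n$.*

*Proof.* Let $y\in G_n$. By Lemma 4.1, its extensions to $G_{n+1}$ map onto $G$ under restriction to $F_r$ and the last generator. By maximality this map is bijective. Induction gives $G_n=G^n$.

So $\hat F_n\mapsto G_n$, with $v\mapsto(\mathrm{id}*v)^*$, is a contravariant functor on free marked groups that takes coproducts to products. The maps $t\mapsto t_1t_2,\ t^{-1},\ 1,\ \zeta$ define a multiplication, an inverse, an identity and an element $z$ of $G$. The axioms of a marked group hold because they hold in the groups $\hat F_n$. Every morphism of free marked groups is given by words, and this proves naturality. ∎

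Write $(x,\phi)\in P_{r+n}$ for the point corresponding to $\phi:F_n\to G$. Let $\pi(\phi)\in P_n$ be its restriction to the second free factor. The map $\pi$ is natural. It is surjective by the case $r=0$ of Lemma 4.1. We write $b(\phi)$ for $b(\pi(\phi))$.

For $u:F_n\to\Pi(X)$, define numbers $w_u(\phi)$ by
$$\langle X;u,e_{(x,\phi)}\rangle=w_u(\phi)\,e_x.$$
By (R), the function $w_{uv}$ is the push-forward of $w_u$ under $\phi\mapsto\phi v$.

Call $u$ *generating* if $\hat F_n\to\Pi(X)$ is onto. Suppose $u$ is generating and $a$ lies in its kernel. Extend the identity of $F_n$ to two maps $F_{n+1}\to\hat F_n$, by $t_{n+1}\mapsto a$ and $t_{n+1}\mapsto1$. They have the same composite with $u$. So $w_u$ has the same push-forward under $\phi\mapsto(\phi,\phi(a))$ and $\phi\mapsto(\phi,1)$. Thus $w_u(\phi)=0$ unless $\phi(a)=1$.

Hence $w_u$ is supported on $\mathrm{Hom}_*(\Pi(X),G)$. Put $w(X,\rho)=w_u(\rho u)$. Comparing $u$ and $u'$ with $u*u'$ shows that this does not depend on the generating map $u$. It is invariant under diffeomorphisms preserving the base frame.

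Since $Z(S^3)$ is one-dimensional, for $b\in B_n$ the bracket $\langle X;u,b\rangle$ is the scalar $Z(X;(u,b))/Z(S^4)$. Multiplying by $e_x$ gives, for every $u$,
$$Z(X;(u,b))=Z(S^4)\sum_\rho w(X,\rho)\,b(\rho u).\tag{9}$$

**Lemma 4.3.**

1. *$w(S^4)=1$, and $w(X\#X',\rho*\rho')=w(X,\rho)\,w(X',\rho')$.*
2. *If $\rho(g)=1$, then $w(X_g,\rho)=w(X,\rho)$.*
3. *$w(S^1\times S^3,\rho)=1$ for every $\rho$.*
4. *$w(X,\rho)$ is unchanged when $\rho$ is conjugated.*

In part 2, $X_g$ denotes the result of surgery on $X$ along $g$.

*Proof.* Part 1 follows from the definition, (7) and Lemma 4.2.

For part 2, lift $g$ to $a\in\hat F_n$. By (R), surgery multiplies the inserted idempotent by $a_*\Omega$. At the point $(x,\rho u)$ this function has the value $\Omega(\rho(g))=\Omega(1)=d\Omega=1$.

For part 3, write $w(g)$ for the value when $\rho(t)=g$. It is nonzero by (8). A handle slide of $X_2$, corrected by twists if necessary, induces $(t_1,t_2)\mapsto(t_1,t_1t_2)$ on $\Pi(X_2)$. Hence $w(g)w(g')=w(g)w(gg')$, and $w$ is constant. By part 2, $w(1)=w(S^4)=1$.

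For part 4, an isotopy can drag the base frame around any loop. So $w$ is invariant under conjugation by the image of $\rho$. By parts 1 and 3, we can put any element of $G$ in this image by adding a summand $S^1\times S^3$. ∎

Thus $w$ is an invariant of closed connected $(G,z)$-manifolds. Extend it multiplicatively to disconnected ones.

Decompose a five-dimensional $(G,z)$-bordism into handles. Handles of index 0, 1 and 2 change the level manifold as follows:

* a 0-handle adds a copy of $S^4$;
* a 1-handle forms the connected sum of two components, or of one component with $S^1\times S^3$;
* a 2-handle performs surgery along some $g$ with $\rho(g)=1$.

Handles of index 5, 4 and 3 perform the inverse operations. By Lemma 4.3, all of these preserve $w$. So $w$ is a character $\alpha:\Omega_4^{G,z}\to\mathbb C^\times$.

Finally, (9) gives $1=\dim A=Z(S^1\times S^3)=Z(S^4)|G|$. **So $Z$ has the partition function (1)**, with $\lambda=1$ in our normalization.

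## 5. Proof of Theorem A

### 5.1. Existence

The map from the classifying space of $(G,z)$-structures to $BSO(4)$ has fibre $BG$. By [RS], there is an invertible super theory of $(G,z)$-manifolds with partition function $\lambda^\chi\alpha$. Its finite path integral is an oriented super TQFT with partition function (1). The state space of this TQFT on $Y$ is $\bigoplus_{[P]}(\mathcal L_P)_{\operatorname{Aut}P}$, where $\mathcal L_P$ is the super line assigned to the structure $P$.

We check that this space is even. Let $Y$ be connected. For one of the automorphisms $g\in\{1,z\}$ of $P$, the structure on the mapping torus extends over $D^2\times Y$. That automorphism has supertrace 1 on $\mathcal L_P$. If $\mathcal L_P$ is odd, $g$ therefore acts by $-1$, and the coinvariants vanish. So the theory takes values in $\mathrm{Vect}_{\mathbb C}$.

### 5.2. Decomposition of the state spaces

Return to the normalized theory of §4. Since $BG$ is rationally acyclic, the signature gives $\Omega_4^{G,z}\otimes\mathbb Q\cong\mathbb Q$. So $|\alpha|=\mu^{\operatorname{sgn}}$ for some $\mu>0$.

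By Novikov additivity, we may replace $Z(W)$ by $\mu^{-\operatorname{sgn}W}Z(W)$. The algebras $B_n$ and the group $G$ do not change, because $U_n$ and $X_n$ have signature zero. We therefore assume $|\alpha|=1$. Reversing orientation now conjugates $\alpha$.

**Lemma 5.1.** *The map $\pi$ identifies $P_n$ with $G^n$ modulo conjugation.*

*Proof.* The inclusion $F_n\to F_{n+1}$ and its conjugate by $t_{n+1}$ induce the same map $P_{n+1}\to P_n$. So the surjection $\pi$ is invariant under conjugation.

Every structure on $S^1\times\partial U_n$ extends over $S^1\times U_n$. Hence (1) gives
$$|P_n|=Z(S^1\times\partial U_n)=\frac1{|G|}\,\#\{(g,\phi)\in G\times G^n:g\phi g^{-1}=\phi\}.$$
By Burnside's lemma, this is the number of conjugation orbits. ∎

Let $M$ be a connected 4-manifold with a structure $P$, represented by $\rho$. Choose a generating $u$ and put $Z(M,P)=Z(M;(u,e_{\pi(\rho u)}))$. By (R), a further insertion $(u',b)$ multiplies this vector by $b(\rho u')$. In particular, the vector does not depend on $u$.

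Suppose $\phi$ does not factor through $u$, and choose $a\in\ker u$ with $\phi(a)\neq1$. Insert the indicator function of $1\in G$ along $u(a)=u(1)$. This multiplies $Z(M;(u,e_{\pi(\phi)}))$ both by 0 and by 1, so that vector vanishes.

Extend the definition to disconnected $M$ by tensor products. We obtain
$$Z(M)=\sum_PZ(M,P),\qquad Z(M',P')\circ Z(M,P)=\sum_RZ(M\cup M',R).\tag{10}$$
The sums run over isomorphism classes, and $R$ is required to restrict to $P$ and $P'$. For closed $X$, (9) gives
$$Z(X,R)=\alpha(X,R)/|\operatorname{Aut}R|.\tag{11}$$

For structures $Q$ on a closed 3-manifold $Y$, the maps $p_Q=Z(I\times Y,Q)$ are therefore orthogonal projections with sum the identity.

**Lemma 5.2.** *Each $p_Q$ has rank at most one. If it has rank one, then $\alpha=1$ on every structure on $S^1\times Y$ that restricts to $Q$.*

*Proof.* We may assume $Y$ is connected. Let $\rho$ represent $Q$, and let $C$ be the centralizer of its image. Structures on $S^1\times Y$ extending $\rho$ correspond to elements $g\in C$, normalized so that $g=1$ extends over $D^2\times Y$. Let $\theta(g)$ be the value of $\alpha$. The product of $Y$ with a pair of pants shows that $\theta$ is a character of $C$. By (F1) and (9),
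$$\operatorname{rank}p_Q=\operatorname{tr}p_Q=|C|^{-1}\sum_{g\in C}\theta(g).$$
This is 1 if $\theta$ is trivial, and 0 otherwise. ∎

For a formal combination $v=\sum a_iM_i$ of bordisms $\emptyset\to Y$, put $\bar v=\sum\bar a_i\bar M_i$. Here $\bar M_i:Y\to\emptyset$ is the orientation reverse of $M_i$.

**Lemma 5.3.** *If $Z(v)\ne0$, then $Z(\bar v)Z(v)>0$.*

*Proof.* It suffices to show that $Z(\bar v)p_QZ(v)>0$ whenever $p_QZ(v)\ne0$. In that case $p_Q$ has rank one. By (10), $Q$ extends to a structure $P$ on some $M:\emptyset\to Y$.

Consider a structure on the double $M\cup\bar M$ that restricts to $P$ on both halves. Attaching $I\times M$ along the two halves gives a bordism to a structure on $S^1\times Y$ that restricts to $Q$. So $\alpha=1$ on it, by Lemma 5.2. At least one such structure exists. By (10) and (11),
$$\beta:=Z(\bar M,P)Z(M,P)>0.$$
Hence $p_Q=\beta^{-1}Z(M,P)Z(\bar M,P)$. Since reversing orientation conjugates (11),
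$$Z(\bar v)p_QZ(v)=\beta^{-1}\,|Z(\bar M,P)Z(v)|^2>0.\qquad∎$$

### 5.3. Uniqueness

Extend $Z$ linearly to formal combinations of bordisms. By duality and Lemma 5.3, a morphism $a$ lies in the kernel of $Z$ exactly when $\operatorname{tr}Z(ab)=0$ for all $b$ in the opposite direction. This description is unaffected by our rescalings. So *the kernel of any indecomposable theory is determined by its values on closed manifolds.*

Let $Z$ and $Z'$ be indecomposable theories with the same such values. Divide the linearized bordism category by their common kernel, and adjoin direct sums and summands. The result is a rigid symmetric category $\mathcal T$ with $\operatorname{End}(1)=\mathbb C$. Both $Z$ and $Z'$ are faithful on it, and its trace pairings are nondegenerate.

Nilpotent endomorphisms have trace zero, because traces can be computed in vector spaces. So the radical of each endomorphism algebra lies in the kernel of the trace pairing, and hence vanishes. By [Ja, Lemma 2], $\mathcal T$ is semisimple abelian. Thus $Z$ and $Z'$ are fibre functors on it.

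Tensor isomorphisms between two fibre functors are represented by a nonempty affine scheme [DM, Theorem 3.2]. Its coordinate ring is spanned by matrix coefficients. It has countable dimension, since there are countably many closed 3-manifolds. A nonzero commutative $\mathbb C$-algebra of countable dimension has a $\mathbb C$-point. Therefore $Z\cong Z'$.

Any theory satisfying (1) has $\dim Z(S^3)=Z(S^1\times S^3)=1$, and so is indecomposable. This proves uniqueness. Together with (F2), §4 and §5.1, it proves Theorem A. ∎

### 5.4. The characteristic-zero part of Theorem B

The bordism category has a countable skeleton. So a TQFT over a field of characteristic zero is defined over a countable subfield, which embeds in $\mathbb C$. We may therefore assume $k=\mathbb C$.

By Proposition 3.5, applied to each summand, $Z((S^2\times S^2)^\circ)$ is invertible in $Z(S^3)$. Homeomorphic closed oriented 4-manifolds become diffeomorphic after adding enough copies of $S^2\times S^2$ [Go]. Cancelling in $Z(S^3)$ shows that they have the same invariant. ∎

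## 6. Theories that detect exotic smooth structures

### 6.1. Proof of Theorem C

If $f$ is the partition function of $Z$, then $f_Y$ factors through the finite-dimensional space $Z(Y)$. Conversely, suppose every $f_Y$ has finite rank.

**Gluing along trees.** For connected $Y$, let $T(Y)$ be the span of the connected bordisms $M:\emptyset\to Y$, modulo the combinations that pair to zero with every $N$. This space is finite-dimensional, and the connected bordisms $N:Y\to\emptyset$ span its dual.

Let $W:\bigsqcup Y_i\to\bigsqcup Y'_j$ be a connected bordism. Cap each boundary component with its own connected bordism, and apply $f$. In each variable separately the result is a row or column of one of the matrices $f_Y$, because the rest of the manifold is connected. So it defines a linear map
$$T(W):\bigotimes T(Y_i)\to\bigotimes T(Y'_j).$$
Extend $T$ to disconnected manifolds and bordisms by tensor products. Cylinders give identity maps.

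Suppose two different connected bordisms are glued along a single component $Y$. Then $T$ of the result is the contraction of the two tensors along $T(Y)$. Indeed, after all other boundary components have been capped, this is the definition of the pairing.

**Removing the other gluings.** Choose a commutative Frobenius algebra $R$ with $\varepsilon(1)=1$ and handle element zero.

* In characteristic $\ell>0$, take $R=k[\mathbb Z/\ell]$, with $\varepsilon$ the coefficient of the identity. Its handle element is $\ell=0$.
* In characteristic zero, take the exterior superalgebra on two odd generators, with $\varepsilon(1)=\varepsilon(\theta_1\theta_2)=1$ and $\varepsilon(\theta_i)=0$. Every multiplication operator has supertrace zero, so the handle element vanishes.

Let $E$ be the associated two-dimensional theory. It takes the value 1 on the sphere and vanishes on every surface with a component of positive genus.

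To a bordism $W$ associate a surface $s(W)$. It has one genus-zero component for each component of $W$, and one incoming or outgoing circle for each incoming or outgoing boundary component of $W$. Define
$$Z(Y)=\bigotimes_{Y_i\in\pi_0Y}\big(T(Y_i)\otimes R\big),\qquad Z(W)=T(W)\otimes E(s(W)).$$
This respects identities, disjoint unions and permutations. For closed connected $X$ it gives $Z(X)=f(X)$.

It remains to check composition. For a composite $W'\circ W$, form the graph whose vertices are the components of $W$ and $W'$, and whose edges are the components along which they are glued.

If the graph is a forest, gluing one edge at a time gives $T(W'\circ W)=T(W')T(W)$. Also $s(W'\circ W)=s(W')\circ s(W)$. So $Z(W'\circ W)=Z(W')Z(W)$.

If the graph has a cycle, then $s(W')\circ s(W)$ has a component of positive genus, so $Z(W')Z(W)=0$. In this case some component of $W'\circ W$ contains a closed nonseparating two-sided hypersurface. Every capping of that component has $b_1>0$. So $T(W'\circ W)=0$, and both sides vanish. ∎

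### 6.2. Input from gauge theory

Let $X$ be closed and connected, with $b_1=0$ and $b^+\ge2$. Let $m_j(X)$ be the sum of the Seiberg–Witten invariants over all spin$^c$ structures whose moduli space has dimension $2j$. Put $m=m_0$. These integers are defined up to an overall sign, which is fixed by a homology orientation. We use two known results.

**(G1) Gluing** [KM, §§3.1–3.6 and §27]. For a closed connected 3-manifold $Y$, the monopole Floer group $\widehat{HM}_\bullet(Y)$ is a finitely generated $\mathbb Z[[U]]$-module. Fix homology orientations on all bordisms. Each connected $M:\emptyset\to Y$ determines $a_M\in\widehat{HM}_\bullet(Y)$. Each connected $N:Y\to\emptyset$ with $b^+(N)\ge2$ determines a $U$-adically continuous homomorphism $\varphi_N:\widehat{HM}_\bullet(Y)\to\mathbb Z$. When $b_1(M\cup_YN)=0$,
$$\varphi_N(U^ja_M)=\pm m_j(M\cup_YN).$$
In the notation of [KM], $a_M=\widehat{HM}_\bullet(M^\circ)(1)$ and $\varphi_N=\langle\overrightarrow{HM}_\bullet(N^\circ)(-),\check1\rangle$.

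**(G2) A dimension bound** ([KKNY, Corollary 1.4], also a consequence of [BF, Theorem 3.7]). Suppose $b_1=0$, that $b^+>2$ is odd, and that the prime $p$ does not divide $(b^+-1)/2$. Then a spin$^c$ structure whose invariant is nonzero modulo $p$ has a moduli space of dimension at most $2p-4$. Hence $m_j\equiv0\pmod p$ for $j\ge p-1$.

**Proposition 6.1.** *Let $X$ and $X'$ be homeomorphic closed connected 4-manifolds with $b_1=0$ and signature at least 3. Suppose $m(X)\ne\pm m(X')$. Then over any field there is an invariant $f$ that distinguishes them, vanishes when $b_1>0$, and has every $f_Y$ of finite rank.*

*Proof.* We may assume $m(X)\ne0$, so that $b^+(X)$ is odd. Choose a prime $p$ dividing none of
$$|H_1(X;\mathbb Z)|,\qquad (b^+(X)-1)/2,\qquad m(X)\pm m(X').$$
This prime is unrelated to the ground field.

Call a closed connected 4-manifold $V$ *admissible* if $H_1(V;\mathbb F_p)=0$ and $V$ has the Euler characteristic and signature of $X$. Then $b^+(V)=b^+(X)$, so (G2) applies to $V$. Put
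$$f(V)=\begin{cases}1&\text{if $V$ is admissible and }m(V)\equiv\pm m(X)\pmod p,\\0&\text{otherwise.}\end{cases}$$
Then $f(X)=1$ and $f(X')=0$, and $f$ vanishes when $b_1>0$. Fix $Y$, and take homology with coefficients in $\mathbb F_p$.

*Reduction to finitely many blocks.* By Mayer–Vietoris, $H_1(M\cup_YN)=0$ exactly when $H_1(Y)$ maps onto both $H_1(M)$ and $H_1(N)$ and the two kernels span $H_1(Y)$. If $H_1(Y)\to H_1(M)$ is onto, then $H_3(M)\cong H^1(M,Y)=0$. Therefore
$$\chi(M)\ge1-\dim H_1(Y)+\dim H_2(M),$$
and likewise for $N$. For an admissible union, $\chi(M)+\chi(N)=\chi(X)$. This bounds the Betti numbers of both pieces.

Discard the pieces that occur in no admissible union; their rows or columns are zero. Define the *type* of a remaining piece to consist of its kernel in $H_1(Y)$, its Euler characteristic and its signature. There are finitely many types, and admissibility of $M\cup_YN$ depends only on the two types. So it suffices to treat one block of $f_Y$, indexed by two types whose unions are admissible.

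*Finite rank of a block.* The two signatures sum to at least 3, so one of them is at least 2. After transposing and reversing $Y$ if necessary, every $N$ in the block has $b^+(N)\ge2$.

Let $L\subset\widehat{HM}_\bullet(Y)$ be the submodule generated by the $a_M$ in the block. It is finitely generated, since $\mathbb Z[[U]]$ is Noetherian. So $\bar L=L/(p,U^{p-1})L$ is a finite set.

By (G1), (G2) and continuity, each $\varphi_N|_L$ modulo $p$ factors through $\bar L$. The row of $M$ therefore depends only on the image of $a_M$ in $\bar L$. So the block has finitely many distinct rows, and has finite rank over every field. ∎

### 6.3. Completion of the proof of Theorem B

Moishezon and Teicher [MT] constructed simply connected minimal complex surfaces $V$ of general type with positive signature. They are Galois closures of generic projections, of degree $n\ge8$. Suppose the branch curve has degree $e$, with $\delta$ nodes and $\nu$ cusps. Then [RT, Lemma 2.1]
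$$c_1^2=\frac{n!}4(e-6)^2,\qquad c_2=n!\Big(\frac{e(e-3)}2+3-\frac{3\delta}4-\frac{4\nu}3\Big).$$
So $\chi(\mathcal O_V)=(c_1^2+c_2)/12$ is a multiple of $n!/144$, and is even. The signature $(c_1^2-2c_2)/3$ is a positive multiple of $n!/36$, and is at least 4.

On a minimal surface of general type with $b^+>1$, only the canonical spin$^c$ structure and its conjugate have nonzero invariants. Up to an overall sign, the values are $1$ and $(-1)^{\chi(\mathcal O_V)}$ [Mo, Chapter 7]. Thus $m(V)=\pm2$.

Put $X=V\#\overline{\mathbb{CP}}{}^2$. Its signature is at least 3, and the blow-up formula gives $m(X)=\pm4$ [GS, §2.4]. Its intersection form is odd and indefinite. By Freedman's theorem [Fr], $X$ is homeomorphic to
$$X'=b^+(X)\,\mathbb{CP}^2\ \#\ b^-(X)\,\overline{\mathbb{CP}}{}^2.$$
All Seiberg–Witten invariants of $X'$ vanish [GS, §2.4].

Proposition 6.1 and Theorem C now give a theory with $Z(X)=1$ and $Z(X')=0$. It is an ordinary TQFT in positive characteristic and a super TQFT in characteristic zero. Together with §5.4, this proves Theorem B. ∎
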